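\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bbm}
\usepackage[utf8]{inputenc}
\usepackage[hidelinks]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\1}{\mathbbm{1}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\NAlg}{\mathrm{NAlg}}
\newcommand{\NSym}{\mathrm{NSym}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\KGL}{\mathrm{KGL}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\HZ}{\mathrm{H}\mathbb{Z}}
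\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Nil}{\mathrm{Nil}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Bet}{\mathrm{B}_{\mathrm{\acute et}}}
\let\scr=\mathcal

\title{Nilpotence in normed motivic spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that algebraic cobordism detects the vanishing of normed motivic spectra over every scheme: if $E \in \NAlg(\SH(S))$ and $E \wedge \MGL \simeq 0$, then $E \simeq 0$.
It follows that motivic homology detects the vanishing of all normed spectra away from the residue characteristics, which answers a question of Bachmann and Hahn.
We also show that detection by motivic homology fails at every residue characteristic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Two theorems govern the vanishing of ring spectra in topology.
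The first is due to Devinatz, Hopkins and Smith \cite{DHS}.
The second was conjectured by May and proved by Mathew, Naumann and Noel \cite{MNN}.

\begin{theorem*}[DHS Nilpotence]
A homotopy ring spectrum $R$ with $R \wedge \MU \simeq 0$ is zero.
\end{theorem*}

\begin{theorem*}[May Nilpotence]
An $\scr E_\infty$-ring spectrum $R$ with $R \wedge \HZ \simeq 0$ is zero.
\end{theorem*}

The proof of the second theorem has two steps: power operations lead from $\HZ$ to $\MU$, and then the first theorem applies.
In the stable motivic category $\SH(S)$ both statements are false, as the $\scr E_\infty$-ring $\1[\eta^{-1}]$ shows.
This ring is not \emph{normed} in the sense of Bachmann and Hoyois \cite{norms}, and for normed spectra Bachmann and Hahn carried out the first step.
Write $\scr S$ for the set of primes that are not invertible on $S$.

\begin{theorem*}[{\cite[Theorem 1.2]{BH}}]
Suppose that $S$ is noetherian of finite dimension and $E \in \NAlg(\SH(S))$.
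If $E \wedge \HZ[\scr S^{-1}] \simeq 0$, then $E \wedge \MGL[\scr S^{-1}] \simeq 0$.
\end{theorem*}

This detects vanishing only for those normed spectra which are also $\MGL$-modules.
Our main result supplies the second step, with no condition on the base and with nothing inverted.

\begin{theorem} \label{thm:MGL}
Let $S$ be a scheme and $E \in \NAlg(\SH(S))$.
If $E \wedge \MGL \simeq 0$, then $E \simeq 0$.
\end{theorem}

Together with the theorem of Bachmann and Hahn over fields, it gives the full motivic form of May's conjecture.

\begin{theorem} \label{thm:HZ}
Let $S$ be a scheme and $E \in \NAlg(\SH(S))$.
If $E \wedge \HZ[\scr S^{-1}] \simeq 0$, then $E[\scr S^{-1}] \simeq 0$.
\end{theorem}

There is also a version for elements, in which nilpotence has its ordinary meaning.

\begin{theorem} \label{thm:elements}
Suppose that no residue field of $S$ is formally real.
Let $E \in \NAlg(\SH(S))$ and $x \in \pi_{2w,w}E$ for some $w \in \Z$.
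Then $x$ is nilpotent if and only if its image in $\MGL_{**}E$ is nilpotent.
If $E \simeq E[\scr S^{-1}]$, the same holds with $\HZ$ in place of $\MGL$.
\end{theorem}

Neither the condition on the degree nor the condition on $S$ can be dropped.
The elements $\eta \in \pi_{1,1}\1$ and, over a formally real field, $1 - \langle -1 \rangle \in \pi_{0,0}\1$ are not nilpotent, and both map to zero in $\MGL$.

\begin{remark}
The proof of Theorem \ref{thm:MGL} uses neither the DHS theorem nor any chromatic input.
If $E \wedge \MGL \simeq 0$, then a Thom spectrum $Y$ over a Grassmannian, which has $d$ cells, becomes a retract of a spectrum with $d-1$ cells after smashing with $E$.
At the characteristic, normed spectra admit exterior powers, and the $d$-th exterior power shows that $E \simeq 0$.
Away from the characteristic we replace it by an idempotent of Jeff Smith.
Comparing $Y$ with its $d$ torus fixed points then shows that certain Euler classes are nilpotent in $E$-cohomology.
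Norms rule this out if $E$ is nonzero and torsion.
\end{remark}

\subsection{A normed spectrum with vanishing motive}
The primes in $\scr S$ have to be inverted, both in Theorem \ref{thm:HZ} and in the theorem of Bachmann and Hahn.

\begin{theorem} \label{thm:example}
For every $p \in \scr S$ there is $E \in \NAlg(\SH(S))$ with $p = 0$ in $\pi_0 E$, such that
\[ E \wedge \HZ \simeq 0 \quad\text{but}\quad E \wedge \MGL \not\simeq 0. \]
\end{theorem}

Over $\F_p$ one can take $E = \KGL/p$.
Thus $\HZ$ detects the vanishing of normed spectra over $S$ if and only if $S$ is a $\Q$-scheme.

\subsection{Normed nilpotence, related work, and open questions}
Following \cite[Definition 1.7]{BH}, call an element $x \in \pi_{**}R$ of a normed spectrum \emph{normed nilpotent} if every normed $R$-algebra in which $x$ is invertible is zero.
Bachmann and Hahn ask for which $R$ this is detected by $\HZ$ \cite[Question 1.8]{BH}.

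\begin{corollary}
Let $R \in \NAlg(\SH(S))$ and $x \in \pi_{**}R$.
Then $x$ is normed nilpotent if and only if its image in $R \wedge \MGL$ is.
If $R \simeq R[\scr S^{-1}]$, the same holds with $\HZ$ in place of $\MGL$.
\end{corollary}
\begin{proof}
Normed nilpotence is preserved by normed maps.
Conversely, if $R \to R'$ inverts $x$, then $R \wedge \MGL \to R' \wedge \MGL$ inverts its image.
If that image is normed nilpotent, then $R' \wedge \MGL \simeq 0$, and Theorem \ref{thm:MGL} gives $R' \simeq 0$.
For $\HZ$ use Theorem \ref{thm:HZ}.
\end{proof}

Theorem \ref{thm:example}, with $x=1$, shows that the hypothesis on $R$ is needed.
The cases known before were $\MGL[\scr S^{-1}]$-algebras \cite[Theorem 1.9]{BH} and, when $1/2 \in S$, elements of odd degree \cite[Theorem 1.10]{BH}.
The latter case rests on the splitting theorem of Bachmann, Elmanto and Heller for normed spectra with $2=0$ \cite{BEH}, and it includes $\eta$ \cite[Example 12.11]{norms}.
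In a different direction, Mattis and Tubach prove a May-type theorem for \'etale motivic spectra \cite{MT}.

Several of our ingredients are borrowed.
Lowering the order of torsion by taking the norm of $\ell^j$ goes back to Nishida \cite{Nishida}, and is central to \cite{MNN} and \cite{BH}.
Lemma \ref{lemm:transfer} is a finite, motivic form of the link between Tate vanishing and the transfer, for which see \cite{CM}.
Smith's idempotents are described in \cite[Appendix C]{Ravenel}, and Kuhn and Lloyd \cite{KL} used them to compare a complex with its fixed points.
That norms at the characteristic behave like derived symmetric powers is an insight of Bachmann \cite{strict}, developed by Bachmann and Hopkins \cite{BHop}.
Lemma \ref{lemm:polynomial} is an instance of it, and \cite{strict} already shows that $\1/p$ is an $\scr E_\infty$-ring in characteristic $p$.

We do not settle the questions in \cite{BH} about the nilpotence of $\tau$ and about Morava $K$-theories.

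\subsection{Organization of the paper}
In \S\ref{sec:normed} we show that a torsion normed spectrum with nilpotent Euler classes is zero.
In \S\ref{sec:acyclic} we show that Euler classes are nilpotent in $\MGL$-acyclic rings.
The characteristic is treated in \S\ref{sec:char}, where we also prove Theorem \ref{thm:example}.
The remaining theorems are deduced in \S\ref{sec:detection}.

\subsection{Conventions}
Schemes are quasi-compact and quasi-separated.
This is no restriction in Theorems \ref{thm:MGL} and \ref{thm:HZ}, which are Zariski local.
A \emph{ring} is an $\scr E_\infty$-ring, $\HZ$ is Spitzweck's spectrum \cite{Spitzweck}, and $T = S^{2,1}$.
For $q: X \to \Spec\, k$ smooth and a virtual bundle $\xi$ on $X$, we write $S^\xi \in \SH(X)$ for the Thom object and $X^\xi = q_\sharp S^\xi$.
We use the six functors, localization and continuity for $\SH$ freely; see \cite{CD} and \cite[Appendix C]{Hoyois}.

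Normed means $\Sm$-normed.
A normed spectrum $E$ has ring maps $f_\otimes E_{X'} \to E_X$ for all finite \'etale $f: X' \to X$ in $\Sm_S$.
Colimits of normed spectra are computed in rings.
Normed spectra are stable under pushforward \cite[Proposition 7.6]{norms}, under inverting integers \cite[Proposition 12.8]{norms}, and under arbitrary base change \cite[Appendix B]{BEH}.
The spectra $\HZ$, $\KGL$ and $\MGL$ are normed \cite[\S\S13--16]{norms}.

\section{Euler classes in normed spectra} \label{sec:normed}

\subsection{Euler classes}
Let $k$ be a field and $B \in \Sm_k$.
For a vector bundle $W$ on $B$, let $W^\circ$ be the complement of the zero section.
The \emph{Euler class} $a(W)$ is the second map in the cofiber sequence
\[ \Sigma^\infty_+ W^\circ \to \1 \xrightarrow{a(W)} S^W \quad\text{in } \SH(B). \]
It commutes with pullback, and $a(W \oplus W') = a(W) \wedge a(W')$.
If $W'$ is a subbundle of $W$, then $a(W)$ factors through $a(W')$.

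Let $E \in \SH(k)$ be a ring.
A map $A \to A'$ in $\SH(B)$ is \emph{$E$-null} if its composite with $A' \to A' \wedge E_B$ is null.
Such maps form a tensor ideal and are stable under pullback.
Given line bundles $L_0, \dots, L_n$ on $B$, put
\[ W_n = \bigoplus_{i \ne j} L_i \otimes L_j^{-1}. \]

\begin{definition}
Let $n \ge 0$ and $N \ge 1$.
We say that $E$ satisfies $\Nil(n,N)$ if there is $c \ge 1$ such that $N \cdot a(W_n^{\oplus c})$ is $E$-null for every $B \in \Sm_k$ and all line bundles $L_0, \dots, L_n$ on $B$.
\end{definition}

It is essential that $c$ does not depend on $B$.
In the rest of this section, $\ell$ is a prime and $k$ contains a primitive $\ell$-th root of unity.
We put $G = \mu_\ell \cong C_\ell$.

\subsection{Norm}
For $f: X' \to X$ finite \'etale, let $\tr_f(1)$ denote the composite $\1 \to f_*\1 \simeq f_\sharp \1 \to \1$ in $\SH(X)$.

\begin{lemma} \label{lemm:norm}
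Let $E \in \NAlg(\SH(k))$ and let $f: X' \to X$ be a $G$-torsor in $\Sm_k$ such that $f_*\scr O$ is a subbundle of $\scr O^{s}$.
Let $W$ be a vector bundle on $X$ and $j \ge 1$.
If $\ell^j a(W)$ is $E$-null, then so is $\ell^{j-1}\tr_f(1)\, a(W^{\oplus s})$.
\end{lemma}
\begin{proof}
The functor $f_\otimes$ is symmetric monoidal and sends $0$ to $0$.
It sends $a(f^*W)$ to $a(W \otimes f_*\scr O)$, because it is given on Thom spaces by Weil restriction \cite[Proposition 3.13]{norms}.
Apply $f_\otimes$ to the null map $\1 \to S^{f^*W} \wedge E_{X'}$ given by $\ell^j a(f^*W)$, and compose with the ring map $f_\otimes E_{X'} \to E_X$.
We find that $f_\otimes(\ell^j)\, a(W \otimes f_*\scr O)$ is $E$-null.
Hence so is $f_\otimes(\ell^j)\, a(W^{\oplus s})$.

The $G$-set of maps from $G$ to a set with $N$ elements has $N$ fixed points and $(N^\ell - N)/\ell$ free orbits.
By distributivity, as in \cite[Corollary 2.10]{BH}, it follows that
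\[ f_\otimes(\ell^j) = \ell^j + (\ell^{j\ell - 1} - \ell^{j-1})\tr_f(1). \]
Since $j\ell - 1 \ge j$ and $\ell^j a(W^{\oplus s})$ is $E$-null, the claim follows.
\end{proof}

\subsection{Transfer}
Let $\chi$ be the standard character of $G$, and let $V$ be a nonzero representation of $G$ without trivial summands.
Then $G$ acts freely on $V^\circ$ and on $(V \oplus \chi)^\circ$.
Put
\[ \Lambda = V^\circ/G, \qquad P = (V \oplus \chi)^\circ/G, \qquad \scr V = (V \times (V \oplus \chi)^\circ)/G. \]
Thus $\scr V$ is a vector bundle on $P$.
Write $\pi: V^\circ \to \Lambda$ for the projection and $t = \tr_\pi(1)$.

\begin{lemma} \label{lemm:transfer}
Let $z: \1 \to F$ and $z': \1 \to F'$ be maps in $\SH(k)$.
Suppose that $t \wedge z$ is null in $\SH(\Lambda)$ and that $a(\scr V) \wedge z'$ is null in $\SH(P)$.
Then $z \wedge z'$ is null.
\end{lemma}
\begin{proof}
\emph{Step 1.}
Twist the sequence defining $a(\scr V)$ by $-\scr V$ and apply the functor $(P \to \Spec\, k)_\sharp$.
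This gives a cofiber sequence
\[ (\scr V^\circ)^{-\scr V} \to P^{-\scr V} \to \Sigma^\infty_+ P \xrightarrow{\partial} \Sigma(\scr V^\circ)^{-\scr V}. \]
The hypothesis on $z'$ says that the composite $\Sigma^\infty_+ P \to \1 \xrightarrow{z'} F'$ vanishes on $P^{-\scr V}$, so it factors through $\partial$.
Restricting to the rational point $o = [0,1] \in P$, we see that $z'$ factors through $\partial \circ o$.
It therefore suffices to show that $(\partial \circ o) \wedge z$ is null.

\emph{Step 2.}
Let $\sigma: \1 \to \Sigma(V^\circ)^{-V}$ be the boundary map of the cofiber sequence
\begin{equation} \label{eq:sphere}
(V^\circ)^{-V} \to S^{-V} \to \1.
\end{equation}
By naturality $\partial \circ o = \iota \circ \sigma$, where $\iota$ is induced by the inclusion $V^\circ \to \scr V^\circ$ of the fiber over $o$.
Consider the homotopy
\[ V^\circ \times \A^1 \to V^\circ \times (V \oplus \chi)^\circ, \qquad (v,u) \mapsto (v, (uv, 1-u)). \]
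Its target is a $G$-torsor over $\scr V^\circ$ on which $\scr V$ becomes the constant bundle $V$.
At $u=0$ the homotopy induces $\iota$.
At $u=1$ it is $G$-equivariant, so it descends to a map $\Lambda \to \scr V^\circ$.
This map pulls $\scr V$ back to $(V \times V^\circ)/G$, which is the tangent bundle $\scr T$ of $\Lambda$.
Hence $\iota$ factors through the map $\Sigma(V^\circ)^{-V} \to \Sigma\Lambda^{-\scr T}$ induced by $\pi$, which we also call $\pi$.
It remains to show that $(\pi \circ \sigma) \wedge z$ is null.

\emph{Step 3.}
Let $b: \Lambda \to \Spec\, k$ be the structure map.
Purity identifies $(V^\circ)^{-V} \to \Lambda^{-\scr T}$ with the result of applying $b_!$ to the counit $\pi_*\1 \simeq \pi_\sharp \1 \to \1$.
Let $\bar\Lambda = \Spec\, k[V]^G$, with structure map $\bar b$, and let $\bar\pi: V \to \bar\Lambda$ be the finite quotient map.
The complement of $\Lambda$ in $\bar\Lambda$ is a rational point.
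Its preimage in $V$ is a nilpotent thickening of the origin, so the unit $\1 \to \bar\pi_*\1$ is an equivalence at this point, by proper base change.
Applying $\bar b_!$ to the localization sequences of $\1$ and $\bar\pi_*\1$, we obtain a map of cofiber sequences
\[
\begin{array}{ccccc}
b_!\1 & \longrightarrow & \bar b_!\1 & \longrightarrow & \1 \\
\big\downarrow{\scriptstyle \theta} & & \big\downarrow & & \big\downarrow{\scriptstyle \simeq} \\
b_!\pi_*\1 & \longrightarrow & \bar b_!\bar\pi_*\1 & \longrightarrow & \1,
\end{array}
\]
in which $\theta$ is induced by the unit $\1 \to \pi_*\1$.
The first map of the bottom row is induced by the inclusion $V^\circ \subset V$, so purity identifies it with the first map of \eqref{eq:sphere}.
The boundary map of the bottom row therefore agrees with $\sigma$ up to an automorphism of $\1$.
Consequently $\sigma$ factors through $\Sigma\theta$, and $\pi \circ \sigma$ factors through $\Sigma b_!(t)$.
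Finally $b_!(t) \wedge z \simeq b_!(t \wedge z)$ by the projection formula, and this map is null.
\end{proof}

\subsection{Torsion normed spectra}
\begin{proposition} \label{prop:normed}
Let $E \in \NAlg(\SH(k))$ with $\ell^r = 0$ in $\pi_0E$.
If $E$ satisfies $\Nil(n,1)$ for some $n$, then $E \simeq 0$.
\end{proposition}
\begin{proof}
We show, for all $n \ge 0$ and $j \ge 1$, that
\begin{equation} \label{eq:step}
\Nil(n+1,1) \text{ and } \Nil(n,\ell^j) \quad\Longrightarrow\quad \Nil(n,\ell^{j-1}).
\end{equation}
Since $\Nil(n,\ell^r)$ always holds, it follows that $\Nil(n+1,1)$ implies $\Nil(n,1)$.
This suffices, because $W_0 = 0$ and so $\Nil(0,1)$ says that $1 = 0$ in $\pi_0E$.

Choose an exponent $c$ that works for both hypotheses of \eqref{eq:step}.
Take $V = (\chi \oplus \chi^{-1})^{\oplus c}$ in the previous subsection.
Then $\scr V = (L \oplus L^{-1})^{\oplus c}$, where $L$ is the line bundle on $P$ associated with $\chi$.
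The schemes $P$ and $\Lambda$ are quasi-affine, so their vector bundles are globally generated.
Dualizing, we find $s$ such that $L$, $L^{-1}$ and $\pi_*\scr O$ are all subbundles of $\scr O^s$.
The integer $s$ depends only on $c$.

Now let $q: B \to \Spec\, k$ be smooth, with line bundles $L_0, \dots, L_n$.
Put
\[ W' = W_n^{\oplus c(s+1)} \qquad\text{and}\qquad F = q_*(S^{W'} \wedge E_B) \in \SH(k). \]
Let $z': \1 \to F$ correspond to $a(W')$, and let $z = \ell^{j-1}z'$.
We check the hypotheses of Lemma \ref{lemm:transfer}.

Lemma \ref{lemm:norm}, applied to $B \times V^\circ \to B \times \Lambda$ and $W = W_n^{\oplus c}$, shows that $\ell^{j-1}t\,a(W')$ is $E$-null on $B \times \Lambda$.
By smooth base change, this says that $t \wedge z$ is null.

On $B \times P$, put $L_{n+1} = L_0 \otimes L$.
Then
\[ W_{n+1} = W_n \oplus \bigoplus_{i=1}^n \left(L_iL_0^{-1}L^{-1} \oplus L_0L_i^{-1}L\right) \oplus L \oplus L^{-1}, \]
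and the middle sum is a subbundle of $W_n^{\oplus s}$.
Thus $W_{n+1}^{\oplus c}$ is a subbundle of $W' \oplus \scr V$.
By $\Nil(n+1,1)$, the class $a(W' \oplus \scr V)$ is $E$-null.
This says that $a(\scr V) \wedge z'$ is null.

We conclude that $z \wedge z'$ is null.
Composing with the multiplication $F \wedge F \to q_*(S^{W' \oplus W'} \wedge E_B)$ shows that $\ell^{j-1}a(W_n^{\oplus 2c(s+1)})$ is $E$-null.
The exponent does not depend on $B$, so \eqref{eq:step} holds.
\end{proof}

\section{Euler classes in \texorpdfstring{$\MGL$}{MGL}-acyclic rings} \label{sec:acyclic}
In this section $k$ is any field and $\ell$ is any prime.
No norms are used.

\subsection{Grassmannians}
We say that $Z \in \SH(k)$ \emph{has $d$ cells} if there is a sequence $0 = Z_0 \to \dots \to Z_d = Z$ with $Z_i/Z_{i-1} \simeq T^{w_i}$ and $w_i \ge 0$.

Fix $1 \le m \le n+1$.
For a vector bundle $U$ of rank $n+1$ on $B \in \Sm_k$, let $g: \Gr_m(U) \to B$ be the Grassmann bundle, with tautological subbundle $\gamma$.
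Put
\[ Y(U) = g_\sharp S^{\gamma - \scr O^m} \in \SH(B). \]
This commutes with base change.
Let $Y = Y(k^{n+1}) \in \SH(k)$, let $\1 \to Y$ be induced by the base point, and let $\bar Y$ be its cofiber.
Put $d = \binom{n+1}{m}$.

\begin{lemma} \label{lemm:retract}
The spectrum $Y$ has $d$ cells, and $\bar Y$ has $d-1$ cells.
If $E \in \SH(k)$ is a ring with $E \wedge \MGL \simeq 0$, then for suitable $m$ and $n$ the map $E \wedge Y \to E \wedge \bar Y$ is a split monomorphism of $E$-modules.
\end{lemma}
\begin{proof}
Choose a Schubert decomposition whose open cell contains the base point, and order its $d$ cells by decreasing dimension.
The union of the first $i$ cells is open; let $Y_i$ be its Thom spectrum.
Vector bundles on affine spaces are trivial, so purity gives $Y_i/Y_{i-1} \simeq T^{w_i}$, where $w_i$ is the codimension of the $i$-th cell.
The base point gives an equivalence $\1 \to Y_1$.
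This proves the first statement.

The spectrum $\MGL$ is a filtered colimit of the spectra $Y$ under $\1$.
Since $\1$ is compact, the map $\1 \to E \wedge Y$ is null for some $m$ and $n$.
Then the $E$-module map $E \to E \wedge Y$ is null, and the second statement follows.
\end{proof}

\subsection{Smith's idempotents}
\begin{lemma} \label{lemm:idempotent}
For every $d \ge 1$ there are $M \ge 1$ and an idempotent $e \in \Z_{(\ell)}[\Sigma_M]$ with the following properties.
\begin{enumerate}
\item It acts as zero on $(\Z_{(\ell)}^{d-1})^{\otimes M}$.
\item Its matrix in the standard basis of $(\Z_{(\ell)}^{d})^{\otimes M}$ has an entry which is a unit.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\lambda$ be the partition with the $d$ rows $(\ell-1)d, (\ell-1)(d-1), \dots, \ell-1$, and let $M = |\lambda|$.
Consider the box in row $i$ and column $(\ell-1)b - u$, where $0 \le u \le \ell-2$.
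Its leg has length $v = d+1-i-b$ and its arm has length $(\ell-1)v + u$.
Its hook length $\ell v + u + 1$ is thus prime to $\ell$.
The Young symmetrizer satisfies $c_\lambda^2 = hc_\lambda$, where $h$ is the product of the hook lengths \cite[4.12 and Lemma 4.26]{FH}.
So $e = c_\lambda/h$ is an $\ell$-integral idempotent.
It acts as zero on $(\Q^{d'})^{\otimes M}$ if and only if $d' < d$ \cite[Theorem 6.3]{FH}.
This gives (1).
It also gives (2), since a nonzero idempotent matrix is not divisible by $\ell$.
\end{proof}

\subsection{Nilpotence of Euler classes}
\begin{proposition} \label{prop:acyclic}
Suppose that $-1$ is a square in $k$.
Let $E \in \SH(k)$ be an $\ell$-local ring with $E \wedge \MGL \simeq 0$.
Then $E$ satisfies $\Nil(n,1)$ for some $n$.
\end{proposition}
\begin{proof}
We localize everything at $\ell$.
Choose $m$, $n$ and $d$ as in Lemma \ref{lemm:retract}, and $M$ and $e$ as in Lemma \ref{lemm:idempotent}.
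For any object $Z$, let $eZ^{\wedge M}$ be the summand of $Z^{\wedge M}$ cut out by $e$.
The switch map of $T \wedge T$ is $\langle -1 \rangle = 1$.
Hence, if $Z$ is a sum of $d'$ powers of $T$, then $e$ acts on $Z^{\wedge M}$ by the same integral matrix as on $(\Z_{(\ell)}^{d'})^{\otimes M}$.

\emph{Step 1: $E \wedge eY(U)^{\wedge M} \simeq 0$ for all $B$ and $U$.}
The cell filtration of $\bar Y$ induces a finite $\Sigma_M$-equivariant filtration of $\bar Y^{\wedge M}$.
Its associated graded is the $M$-th power of a sum of $d-1$ powers of $T$, on which $e$ acts as zero.
So the telescope of $e$ has trivial associated graded, and $e\bar Y^{\wedge M} \simeq 0$.
Taking $M$-th tensor powers in $E$-modules, Lemma \ref{lemm:retract} shows that $E \wedge eY^{\wedge M}$ is a retract of $E \wedge e\bar Y^{\wedge M} \simeq 0$.
This proves the claim for trivial $U$.
The general case follows, since vanishing is Zariski local on $B$.

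\emph{Step 2: fixed points.}
Let $U = L_0 \oplus \dots \oplus L_n$.
For each of the $d$ subsets $I \subset \{0, \dots, n\}$ of size $m$, put
\[ L_I = \bigoplus_{i \in I} L_i, \qquad N_I = \mathrm{Hom}(L_I, L_{I^c}), \qquad A_I = S^{L_I - \scr O^m}, \qquad A_I' = A_I \wedge S^{N_I}. \]
Note that $N_I$ is a summand of $W_n$.
The subbundles $L_I$ define pairwise disjoint sections of $\Gr_m(U)$.
Taking graphs identifies $N_I$ with an open neighborhood of the $I$-th section, on which $\gamma \cong L_I$.
The section induces a map $A_I \to Y(U)$, and collapsing its complement gives $Y(U) \to A_I'$ by excision.
The composite
\[ f: \bigoplus_I A_I \to Y(U) \to \bigoplus_I A'_I \]
is diagonal, with entries $f_I = A_I \wedge a(N_I)$.
The map $e \circ f^{\wedge M}$ factors through $eY(U)^{\wedge M}$, so it is $E$-null by Step 1.

\emph{Step 3: a matrix entry.}
The $M$-th powers of the source and target of $f$ are sums of invertible objects $A_\alpha$ and $A'_\alpha$, indexed by words $\alpha = (I_1, \dots, I_M)$.
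Choose words $\alpha$ and $\alpha'$ for which the $(\alpha',\alpha)$-entry of the matrix in Lemma \ref{lemm:idempotent}(2) is a unit.
The corresponding entry of $e \circ f^{\wedge M}$ is a composite
\[ A_\alpha \xrightarrow{f_{I_1} \wedge \dots \wedge f_{I_M}} A'_\alpha \xrightarrow{\kappa} A'_{\alpha'}, \]
where $\kappa$ is an entry of $e$.
Over an open subset on which all the $L_i$ are trivial, every $A'_I$ is the same power of $T$, and $\kappa$ is multiplication by our unit.
So $\kappa$ is an equivalence.
It follows that $a(N_{I_1} \oplus \dots \oplus N_{I_M})$ is $E$-null, and hence so is $a(W_n^{\oplus M})$.
Thus $\Nil(n,1)$ holds with $c = M$.
\end{proof}

\section{Extended powers at the characteristic} \label{sec:char}
In this section $k$ is a field of characteristic $p > 0$.
The free normed spectrum on $X \in \SH(k)$ decomposes naturally as
\[ \NSym(X) \simeq \bigvee_{n \ge 0} D_n(X), \]
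where $D_n$ is the motivic extended power, a Thom spectrum over $\Bet\Sigma_n$; see \cite[\S16.4]{norms} and \cite[Theorem 3.10]{Mackey}.
The multiplication $X \wedge \NSym(X) \to \NSym(X)$ is the sum of natural maps $X \wedge D_{n-1}(X) \to D_n(X)$.

We need the following facts from \cite[Proposition 2.1, Lemma 2.2 and its proof]{strict}.
\begin{enumerate}
\item[(a)] If $H$ is a finite $p$-group, then $\Bet H$ is motivically contractible over $k$.
\item[(b)] Let $\ell$ be a prime, and let $X$ be a scheme without formally real residue fields.
If $f: X' \to X$ is finite \'etale of degree prime to $\ell$, then $\tr_f(1)$ is invertible in $\SH(X)_{(\ell)}$.
In particular $f^*$ is conservative on $\ell$-local objects.
\item[(c)] The ring $\pi_0\1_{(p)} = \mathrm{GW}(k)_{(p)}$ is local.
\end{enumerate}

\subsection{Free normed spectra on Tate spheres}
\begin{lemma} \label{lemm:polynomial}
For $w, n \ge 0$, the multiplication $T^{wn} \to D_n(T^w)$ is a $p$-local equivalence.
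\end{lemma}
\begin{proof}
For $H \subset \Sigma_n$, let $M_H$ be the Thom spectrum over $\Bet H$ of $w$ copies of the permutation bundle.
The map in question is $M_{\{1\}} \to M_{\Sigma_n}$.
Over a field, Thom spectra of vector bundles are invariant under motivic equivalences of the base \cite[Proposition 16.9]{norms}.
Let $H$ be a Sylow $p$-subgroup.
By (a), the map $M_{\{1\}} \to M_H$ is an equivalence.

We may model $\Bet H \to \Bet\Sigma_n$ as the colimit of finite \'etale maps $f_i: U_i/H \to U_i/\Sigma_n$, where the $U_i$ are free open subsets of representations \cite[\S4.2]{MV}.
Each $f_i$ is a base change of $f_{i+1}$.
The maps $\1 \to f_{i\sharp}\1 \to \1$ therefore induce maps $M_{\Sigma_n} \to M_H \to M_{\Sigma_n}$.
By (b), their composite is a $p$-local equivalence.
So $T^{wn} \to D_n(T^w)$ is $p$-locally a split epimorphism, and by (c) it is either zero or an equivalence.
It is not zero, since its composite with the Thom class $D_n(T^w) \to T^{wn} \wedge \MGL_{(p)}$ is the unit.
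\end{proof}

\begin{corollary} \label{cor:cofiber}
Let $w \ge 0$.
\begin{enumerate}
\item Let $A$ be a ring under $\NSym(T^w)$, and let $x: T^w \to A$ be the image of the generator.
Then $A \otimes_{\NSym(T^w)} \NSym(0)$ is $p$-locally the cofiber of $x: T^w \wedge A \to A$.
\item A cofiber sequence $T^w \to X \to X'$ induces $p$-local cofiber sequences
\[ T^w \wedge D_{n-1}(X) \to D_n(X) \to D_n(X') \qquad (n \ge 1). \]
\end{enumerate}
\end{corollary}
\begin{proof}
By Lemma \ref{lemm:polynomial}, the sequence of $\NSym(T^w)$-modules
\[ T^w \wedge \NSym(T^w) \to \NSym(T^w) \to \NSym(0) \simeq \1 \]
is $p$-locally a cofiber sequence.
Tensoring with $A$ gives (1).
Now take $A = \NSym(X)$.
Since $\NSym$ preserves pushouts, we get a $p$-local cofiber sequence $T^w \wedge \NSym(X) \to \NSym(X) \to \NSym(X')$.
Its summands are the sequences in (2).
\end{proof}

\subsection{Determinants}
Up to a shift, $D_n(\Sigma Z)$ is the $n$-th exterior power of $Z$.

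\begin{lemma} \label{lemm:determinant}
If $Z$ has $d$ cells, then $D_d(\Sigma Z)_{(p)}$ is the $p$-localization of a sphere, and $D_n(\Sigma Z)_{(p)} \simeq 0$ for $n > d$.
\end{lemma}
\begin{proof}
This is clear for $d = 0$.
For $d > 0$ there is a cofiber sequence $T^w \to \Sigma Z' \to \Sigma Z$ in which $Z'$ has $d-1$ cells.
Corollary \ref{cor:cofiber}(2) gives $p$-local cofiber sequences
\[ T^w \wedge D_{n-1}(\Sigma Z') \to D_n(\Sigma Z') \to D_n(\Sigma Z). \]
By induction, the middle term vanishes for $n \ge d$.
The first term is a sphere for $n = d$ and vanishes for $n > d$.
\end{proof}

\begin{proposition} \label{prop:char}
Let $E \in \NAlg(\SH(k))$ be $p$-local.
If $E \wedge \MGL \simeq 0$, then $E \simeq 0$.
\end{proposition}
\begin{proof}
Choose $Y$ as in Lemma \ref{lemm:retract}.
For any $X$, the spectrum $E \wedge \NSym(X)$ is the free normed $E$-algebra on the $E$-module $E \wedge X$, so it is a functor of that module.
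Hence $E \wedge \NSym(\Sigma Y) \to E \wedge \NSym(\Sigma\bar Y)$ is a split monomorphism.
So is its summand
\[ E \wedge D_d(\Sigma Y) \to E \wedge D_d(\Sigma \bar Y). \]
By Lemma \ref{lemm:determinant}, the source is a suspension of $E$ and the target is zero.
\end{proof}

\subsection{The Moore spectrum}
\begin{proof}[Proof of Theorem \ref{thm:example}]
First work over $\F_p$.
Form the pushout of the two normed maps $\NSym(\1) \to \1$ that send the generator to $p$ and to $0$, and localize it at $p$.
By Corollary \ref{cor:cofiber}(1), the result is a normed structure on the Moore spectrum $\1/p$.
Thus $K = \KGL \wedge \1/p$ is normed, and $p = 0$ in $\pi_0K$.

The ring $\pi_{2*,*}(K \wedge \HZ)$ is an $\F_p$-algebra.
The orientations of $\HZ$ and $\KGL$ give it isomorphic formal group laws $x+y$ and $x+y-\beta xy$, where the Bott element $\beta$ is a unit.
Their $p$-series are $0$ and $\pm\beta^{p-1}x^p$.
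So the ring is zero, and $K \wedge \HZ \simeq 0$.

Now let $p \in \scr S$, so that the closed subscheme $i: S_p \to S$ defined by $p$ is nonempty.
Put $E = i_*K_{S_p}$.
This is a normed spectrum with $p=0$, and $E \wedge \HZ \simeq i_*(K \wedge \HZ)_{S_p} \simeq 0$ by the projection formula.
At a point $s \in S_p$ we have $E_s \simeq K_s$, and $\pi_0K_s = \Z/p$.
Since $K_s$ is oriented, it is a retract of $K_s \wedge \MGL$.
Hence $E \wedge \MGL \not\simeq 0$.
\end{proof}

\section{Detecting zero normed spectra} \label{sec:detection}

\subsection{Reduction to fields}
\begin{lemma} \label{lemm:points}
Let $A \in \SH(S)$ be a ring.
If $A_s \simeq 0$ for all $s \in S$, then $A \simeq 0$.
\end{lemma}
\begin{proof}
We may assume that $S = \Spec\, R$.
Suppose that $A \not\simeq 0$.
By continuity, the functor $R' \mapsto \pi_0A_{R'}$ on $R$-algebras preserves filtered colimits.
So by Zorn's lemma there is an ideal $I$ maximal such that $A_{R/I} \not\simeq 0$.
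Replace $R$ by $R/I$.
For every nonzero $f \in R$ we now have $A_{R/f} \simeq 0$, and hence $A_{R[1/f]} \not\simeq 0$ by localization.
If $fg = 0$ with $f, g \ne 0$, then $R[1/f]$ is an $R/g$-algebra, so $A_{R[1/f]} \simeq 0$, which is absurd.
Thus $R$ is a domain.
By continuity, $A$ is nonzero at its generic point, contrary to the hypothesis.
\end{proof}

\subsection{Proofs of the main theorems}
\begin{proof}[Proof of Theorem \ref{thm:MGL}]
By Lemma \ref{lemm:points} we may assume that $S = \Spec\, k$ for a field $k$.
We may also assume that $k$ is separably closed, as in \cite[Lemma 5.4]{BH}.
Indeed, if $E$ vanishes over the separable closure, then by continuity it vanishes over some finite separable $f: \Spec\, k' \to \Spec\, k$, and there is a ring map $0 \simeq f_\otimes E_{k'} \to E$.

It suffices to show that the normed spectrum $E_{(\ell)}$ vanishes for every prime $\ell$.
If $\ell$ is the characteristic of $k$, this is Proposition \ref{prop:char}.
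Suppose that it is not.
Since $-1$ is a square in $k$, the ring $\1_\Q$ is orientable \cite[\S16.2]{CD}.
So $E_\Q$ is a retract of $E \wedge \MGL_\Q \simeq 0$, and therefore $\ell^r = 0$ in $\pi_0E_{(\ell)}$ for some $r$.
By Proposition \ref{prop:acyclic}, $E_{(\ell)}$ satisfies $\Nil(n,1)$ for some $n$.
By Proposition \ref{prop:normed}, it is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:HZ}]
Put $E' = E[\scr S^{-1}]$ and let $s \in S$.
Then $E'_s$ is a normed spectrum over a field whose exponential characteristic is invertible in $E'_s$, and $E'_s \wedge \HZ \simeq 0$.
The theorem of Bachmann and Hahn gives $E'_s \wedge \MGL \simeq 0$, so $E'_s \simeq 0$ by Theorem \ref{thm:MGL}.
We conclude by Lemma \ref{lemm:points}.
\end{proof}

\subsection{Nilpotence of elements}
\begin{lemma} \label{lemm:invert}
Let $k$ be a field which is not formally real, $E \in \NAlg(\SH(k))$ and $x \in \pi_{2w,w}E$.
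Then $E[x^{-1}]$ is normed.
\end{lemma}
\begin{proof}
By \cite[Proposition 3.1(1)]{BH}, it suffices to show that the norm $\N_{K'/K}(x)$ is invertible in $E_K[x^{-1}]$ for every field $K/k$ and every finite separable extension $K'/K$.
After choosing a basis of $K'$, this norm lies in $\pi_{2*,*}E_K$.
Homogeneous elements of $\pi_{**}E_K$ commute up to central units, and we ignore such units below.

Invertibility can be checked after localizing at each prime $\ell$.
By fact (b) of \S\ref{sec:char}, we may then replace $K$ by a finite separable extension of degree prime to $\ell$.
Passing to the fixed field of a Sylow subgroup, we arrange that $K'$ is a product of towers of cyclic extensions of degree $\ell$, and that $\mu_\ell \subset K$ unless $\ell$ is the characteristic.
We show that $\N_{K'/K}(x)$ divides a power of $x$.
Norms are multiplicative and transitive, so it is enough to treat one cyclic extension of degree $\ell$.

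Such an extension is the fiber, over a rational point $u$, of the Kummer cover $f: \Gm \to \Gm$ or of the Artin--Schreier cover $f: \A^1 \to \A^1$.
In both cases $f_*\scr O$ is free, so $\N_f(x)$ is an untwisted $E$-cohomology class of the base.
The fiber over $1 \in \Gm$, respectively $0 \in \A^1$, is split, and there this class is $x^\ell$.
In the Artin--Schreier case, homotopy invariance gives $\N_{K'/K}(x) = x^\ell$.
In the Kummer case we get $\N_{K'/K}(x) = x^\ell + [u]y$ for some $y \in \pi_{**}E_K$, where $[u] \in \pi_{-1,-1}\1_K$.
We have $[u]^2 = [u][-1]$ \cite[Lemma 3.7]{Morel}, and $[-1]$ is nilpotent because $K$ is not formally real \cite[Theorem 35]{realetale}.
So $\N_{K'/K}(x)$ differs from $x^\ell$ by a nilpotent element, and it divides a power of $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:elements}]
If $x$ is nilpotent, so are its Hurewicz images.
Suppose that its image in $\MGL_{**}E$ is nilpotent, so that $E[x^{-1}] \wedge \MGL \simeq 0$.
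For each $s \in S$, the spectrum $E_s[x^{-1}]$ is normed by Lemma \ref{lemm:invert}, and hence zero by Theorem \ref{thm:MGL}.
By Lemma \ref{lemm:points}, the ring $E[x^{-1}]$ is zero.
Since $\1$ is compact, $x$ is nilpotent.
For $\HZ$, use Theorem \ref{thm:HZ} in place of Theorem \ref{thm:MGL}.
\end{proof}

\end{document}
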